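\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=25mm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ass}[theo]{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\osc}{osc}

\title[Collisionless plasmas in incoherent light]{Collisionless plasmas in incoherent light\\ {\small From Vlasov-Maxwell to Vlasov-Maxwell-Fokker-Planck}}
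\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} We derive an irreversible kinetic equation from the three-dimensional relativistic Vlasov-Maxwell system, with no collisions and no forcing. Randomness enters only through the initial field, which contains a Gaussian radiation of wavelength $\eps^4$ and amplitude $\eps^{-3}$. As $\eps\to0$, the solutions approach in probability the set of weak solutions of a Vlasov-Maxwell-Fokker-Planck system. The diffusion matrix is explicit and positive definite, and it describes induced Compton scattering. The result holds on any bounded time interval, for smooth compactly supported plasmas of any size, without symmetry. The proof combines correctors indexed by light cones, a self-averaging lemma based on convexity, and a uniform bound on the energy drawn from the radiation.

{\small\tableofcontents}

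\section{Main results}\label{s:main}

Let $(\mathcal X,d)$ be a metric space of functions on a time interval $[0,T]$. Take a well-posed Cauchy problem, and add to fixed initial data a random term which oscillates faster and faster as $\eps\in\,]0,1]$ goes to zero. This produces random elements ${\rm U}^\eps$ of $\mathcal X$. Take also a second Cauchy problem, deterministic and independent of $\eps$, and call $\cW\subset\mathcal X$ the set of its solutions.

\begin{defi}[Effective model]\label{d:eff}
The second problem is an effective model for $\{{\rm U}^\eps\}_\eps$ when $\cW\neq\emptyset$ and $d({\rm U}^\eps,\cW)\to0$ in probability as $\eps\to0$.
\end{defi}

\noindent This notion concerns single realizations. For nonlinear equations this is essential, since ensemble averages do not obey a closed system. It does not require uniqueness for the second problem. When uniqueness holds, it reduces to convergence in probability.

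\noindent Plasma turbulence theory asserts that a collisionless plasma containing waves with random phases has an effective model with a diffusion in momentum. This is well established for test particles in a prescribed random force. To our knowledge, it has remained open to obtain a non-zero diffusion from a \emph{self-consistent} Vlasov system evolving by itself from random initial data. The obstructions are discussed by Bardos and Besse \cite{BB1,BB2}.

\noindent We obtain such a limit for the relativistic Vlasov-Maxwell (RVM) system, the waves being light waves. Subsection \ref{ss:limit} contains the statement (Theorem \ref{t:main}). Subsection \ref{ss:appl} draws a consequence about irreversibility (Theorem \ref{t:diss}).

\subsection{On the diffusion limit of the RVM system}\label{ss:limit}

For a momentum $p\in\RR^3$ and a field $F=(E,B)$, we write
\[ \gamma:=\sqrt{1+|p|^2},\qquad v:=p/\gamma,\qquad K_F:=E+v\times B . \]
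The RVM system for $f(t,x,p)\geq0$ and $F(t,x)$ reads
\begin{gather}
\partial_tf+v\cdot\nabla_xf+K_F\cdot\nabla_pf=0,\label{e:V}\\
\partial_tE-\nabla\times B=-\int vf\,dp,\qquad \partial_tB+\nabla\times E=0,\qquad \nabla\cdot E=\int f\,dp,\qquad\nabla\cdot B=0.\label{e:M}
\end{gather}

\begin{ass}\label{a:data}
We have $0\le f_0\in C_c^\infty(\RR^6)$. The field $G_0=(E_0,B_0)$ belongs to $L^2(\RR^3)$ and is bounded with all its derivatives. Moreover $\nabla\cdot E_0=\int f_0\,dp$ and $\nabla\cdot B_0=0$.
\end{ass}

\noindent Let $\Sigma:=\Sp\times\{1,2,3\}$, with the product $d\sigma$ of the surface and counting measures. For $\sigma=(\omega,j)$, let $e_\sigma$ be the orthogonal projection on $\omega^\perp$ of the $j$-th basis vector. Let $W$ be a real Gaussian white noise on $\RR\times\Sigma$, defined on $(\Omega,\PP)$. Fix any real non-zero profile $h(r,\omega)\in C_c^\infty(]0,1[\,\times\Sp)$, and set $h':=\partial_rh$. The \emph{radiation} is
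\begin{equation}\label{e:R}
R^\eps(t,x):=\frac1{\eps^3}\int_{\RR\times\Sigma}h'\Bigl(\frac{t-\omega\cdot x}{\delta}-u,\omega\Bigr)\,(e_\sigma,\omega\times e_\sigma)\,W(du\,d\sigma),\qquad\delta:=\eps^4 .
\end{equation}
It is a smooth solution of the vacuum Maxwell equations, stationary in law. It derives from a potential of size $\eps$, and so it tends to zero in the sense of distributions.

\noindent We solve \eqref{e:V}-\eqref{e:M} with the data $(f_0,G_0+R^\eps(0))$. The solution $(f^\eps,F^\eps)$ is smooth and global (Paragraph \ref{p:smooth}). We put $G^\eps:=F^\eps-R^\eps$. Then ${\rm U}^\eps:=(f^\eps,G^\eps)$ starts from $(f_0,G_0)$, and it satisfies \eqref{e:M} together with
\begin{equation}\label{e:Veps}
\partial_tf^\eps+v\cdot\nabla_xf^\eps+(K_{G^\eps}+K_{R^\eps})\cdot\nabla_pf^\eps=0 .
\end{equation}

\noindent We now describe the limit. Given directions $\omega_1,\omega_2$, let $\kappa_i:=1-\omega_i\cdot v$. With $\hat h(\nu,\omega):=\int e^{-i\nu r}h(r,\omega)\,dr$, define
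\[ \Gamma:=\frac1{4\pi\kappa_1\kappa_2}\int_\RR\nu^2\,\Bigl|\hat h\Bigl(\frac\nu{\kappa_1},\omega_1\Bigr)\Bigr|^2\,\Bigl|\hat h\Bigl(\frac\nu{\kappa_2},\omega_2\Bigr)\Bigr|^2d\nu,\qquad \cos\Theta:=1-\frac{1-\omega_1\cdot\omega_2}{\gamma^2\kappa_1\kappa_2}, \]
\begin{equation}\label{e:D}
D(p):=\frac1{2\gamma^2}\iint_{\Sp\times\Sp}\Gamma\,(1+\cos^2\Theta)\,\Bigl(\frac{\omega_1}{\kappa_1}-\frac{\omega_2}{\kappa_2}\Bigr)^{\otimes2}d\omega_1\,d\omega_2 .
\end{equation}
The matrix $D$ is smooth, bounded and positive definite (Lemma \ref{l:D}). The Vlasov-Maxwell-Fokker-Planck (VMFP) system consists of \eqref{e:M} for a field $G$, coupled with
\begin{equation}\label{e:FP}
\partial_tf+v\cdot\nabla_xf+K_G\cdot\nabla_pf=\nabla_p\cdot(D\nabla_pf).
\end{equation}
To a pair $(f,G)$ and a test function $\varphi\in C_c^\infty([0,T[\,\times\RR^6)$, we attach
\begin{align*}
\cE(t)&:=\iint\gamma f(t)\,dx\,dp+\frac12\int|G(t)|^2dx,\\
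\Res(\varphi)&:=\iint f_0\,\varphi(0)\,dx\,dp+\int_0^T\!\!\iint f\,\bigl(\partial_t\varphi+v\cdot\nabla_x\varphi+K_G\cdot\nabla_p\varphi+\nabla_p\cdot(D\nabla_p\varphi)\bigr)\,dx\,dp\,dt .
\end{align*}
We write $\cE^\eps$ and $\Res^\eps$ when the pair is ${\rm U}^\eps$.

\begin{defi}[Weak solutions]\label{d:weak}
The set $\cW$ consists of the pairs $(f,G)$ such that:
\begin{itemize}
\item $0\le f\le\|f_0\|_\infty$, $\iint f(t)=\iint f_0$ for almost all $t$, and $\cE\in L^1(0,T)$;
\item $G$ solves \eqref{e:M} in the sense of distributions, with initial value $G_0$;
\item $\Res(\varphi)=0$ for all $\varphi$.
\end{itemize}
\end{defi}

\noindent Let $\mathcal X:=L^1([0,T]\times\RR^6)\times L^2([0,T]\times\RR^3;\RR^6)$ and $\rho_\psi[f]:=\int f\,\psi(p)\,dp$. Fix a sequence $\psi_n\in C_c^\infty(\RR^3)$ which is dense in $C_0(\RR^3)$, and a sequence $\Phi_n$ which is dense in $L^2([0,T]\times\RR^3;\RR^6)$. The distance
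\[ d\bigl((f,G),(\tilde f,\tilde G)\bigr):=\sum_{n\ge1}2^{-n}\min\Bigl(1,\ \|\rho_{\psi_n}[f-\tilde f]\|_{L^1_{t,x}}+|\langle G-\tilde G,\Phi_n\rangle|\Bigr) \]
measures momentum averages strongly and fields weakly.

\begin{theo}[From RVM to VMFP]\label{t:main}
Fix $T>0$ and data as in Assumption \ref{a:data}. The VMFP system is an effective model for $\{{\rm U}^\eps\}_\eps$. Moreover, for every test function $\varphi$, we have
\begin{equation}\label{e:quant}
\sup_{0<\eps\le1}\ \sup_{0\le t\le T}\ \EE\,\cE^\eps(t)<\infty,\qquad \EE\,|\Res^\eps(\varphi)|\le C_\varphi\,\eps .
\end{equation}
\end{theo}

\noindent Let us delimit the scope of this statement. We do not prove that $\cW$ has only one element. The waves are present at $t=0$, and they are not produced by an instability. They carry much more energy than the plasma, so that $D$ is determined by their initial spectrum. The closed quasilinear system of electrostatic turbulence, in which the spectrum evolves, is not treated here.

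\subsection{Application: irreversibility without collisions}\label{ss:appl}

\subsubsection{The physical model}
A plasma lit by an intense incoherent source is heated by induced Compton scattering \cite{Dr,Pe,Ze}. Formula \eqref{e:D} displays this mechanism. Two waves with the same Doppler shifted frequency $\nu$ have the wave vectors $\nu\omega_1/\kappa_1$ and $\nu\omega_2/\kappa_2$. Their beat pushes the particle along the difference of these vectors. The angle between the two rays in the rest frame of the particle is $\Theta$, and $1+\cos^2\Theta$ is the Thomson factor.

\subsubsection{The dissipation}
The RVM flow is reversible, and $\|f^\eps(t)\|_{L^2}=\|f_0\|_{L^2}$ for every realization. This conservation law is lost in the limit.

\begin{theo}[Dissipative anomaly]\label{t:diss}
Assume that $f_0\not\equiv0$. For every $(f,G)\in\cW$, we have $\nabla_pf\in L^2_{loc}$ and, for almost all $t$,
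\begin{equation}\label{e:diss}
\|f(t)\|_{L^2}^2+2\int_0^t\!\!\iint D\nabla_pf\cdot\nabla_pf\,dx\,dp\,ds=\|f_0\|_{L^2}^2 .
\end{equation}
The integral is strictly increasing in $t$. There is no sequence $\eps_j\to0$ along which $f^{\eps_j}$ converges in probability in $L^2([0,T]\times\RR^6)$.
\end{theo}

\section{Detailed introduction}\label{s:intro}

We place Theorem \ref{t:main} among earlier results (Subsection \ref{ss:hist}) and identify three difficulties (Subsection \ref{ss:diff}). We then list the tools that we borrow (Subsection \ref{ss:prev}) and outline the proof (Subsection \ref{ss:plan}).

\subsection{Historical background}\label{ss:hist}

\subsubsection{Particles in a prescribed random force}
The diffusion of particles by random waves is the basis of quasilinear theory \cite{DP,VVS}. For a given mixing force, the diffusion limit is due to Kesten and Papanicolaou \cite{KP}, see also \cite{EP,KR}. Eulerian proofs were given by Poupaud-Vasseur \cite{PV} and Loeper-Vasseur \cite{LV}. Self-averaging was obtained in \cite{BKR} from the asymptotic independence of two trajectories. In these mathematical works, the particles do not act on the field.

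\subsubsection{Self-consistent fields}
Bardos and Besse \cite{BB1,BB2} study the weak turbulence scaling of the Vlasov-Poisson system. They show that compactness in time of the self-consistent field forces the diffusion to vanish. They recover a non-zero diffusion when this field is replaced by a prescribed random one. Flandoli and Luo \cite{FL} keep the electrostatic mean field and add an external noise, white in time, which becomes a diffusion in a scaling limit. These are the closest results that we know. Theorem \ref{t:main} keeps the full Maxwell coupling, and the evolution is deterministic once the data are drawn.

\subsubsection{The Cauchy problem}
Global weak solutions of the RVM system go back to DiPerna and Lions \cite{DL}. Glassey and Strauss \cite{GS} reduced global regularity to a bound on the momentum support. This bound was recently established for large data in the preprint \cite{OAI}. We use \cite{OAI} only to know that ${\rm U}^\eps$ is smooth on $[0,T]$ for each fixed $\eps$. No estimate is taken from it.

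\subsection{The impact of non-resonance and of fast particles}\label{ss:diff}

\begin{itemize}
\item[i)] \emph{The usual diffusion vanishes.} Along a trajectory, the phase $t-\omega\cdot x$ increases at the rate $\kappa=1-\omega\cdot v>0$. No particle resonates with a single light wave, and the matrix of \cite{KP} is zero. The matrix $D$ is quartic in $h$.
\item[ii)] \emph{There is no mixing in time.} All the randomness is present at $t=0$. A wave which reaches a particle has already crossed the plasma and acted on other particles. Thus $f^\eps(t)$ is not independent of the later values of $R^\eps$.
\item[iii)] \emph{The conserved energy is of no help.} The energy density of $R^\eps$ is of order $\eps^{-6}$. To pass to the limit in $K_Gf$, we must show that the plasma absorbs only a bounded amount of it. This involves all momenta, whereas $\kappa$ can be as small as $\gamma^{-2}$ up to a constant.
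\end{itemize}

\subsection{Previous approaches}\label{ss:prev}

\subsubsection{Transversality}
The division by $\kappa$ underlies the representation of Glassey-Strauss \cite{GS} and the non-resonant smoothing of Bouchut-Golse-Pallard \cite{BGP}. Pallard \cite{Pa} exploited the nesting of the backward cones issued from a trajectory. Cheverry and Ibrahim \cite{CI} decompose the field into plane waves, integrate the increment of $\gamma$ along characteristics, and average the resulting negative powers of $\kappa$ over the sphere. We use these techniques for the first corrector and in Paragraph \ref{p:elem}.

\subsubsection{Correctors and compactness}
Perturbed test functions come from Papanicolaou-Stroock-Varadhan \cite{PSV}, see \cite{DV} for kinetic equations. Lemma \ref{l:avg} is a Lagrangian variant of the averaging lemmas of \cite{DL,GLPS}. Arguing on the supports of chaos kernels, as we do in Lemma \ref{l:self}, is customary in the theory of noises \cite{Ts}.

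\subsection{Plan of the text, and main ideas}\label{ss:plan}

\subsubsection{Content of Section \ref{s:weak}}
We attach a $\sigma$-algebra $\cF_z$ to each space-time point $z$. By causality, the nonlinear solution at $z$ is $\cF_z$-measurable. Four correctors turn the force $K_R$ into the operator $\nabla_p\cdot D\nabla_p$, up to terms which are conditionally centered. Orthogonality in time shows only that the largest of these terms is bounded. To make it small, we show that a given chaos configuration contributes only near the corners of a convex function of $x$. This settles i) and ii) without any stability estimate for the flow.

\subsubsection{Content of Section \ref{s:energy}}
We apply the correctors to the function $\gamma$, leaving out the waves which almost travel with the particle. The resulting errors are borderline at $\gamma\sim\eps^{-1}$. A dispersion estimate for fast particles supplies the missing power of $\eps$. This settles iii), and Theorem \ref{t:main} follows by compactness.

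\subsubsection{Content of Section \ref{s:appl}}
We prove Theorem \ref{t:diss} by a parabolic energy estimate.

\section{The proof of an approximate weak formulation}\label{s:weak}

From now on, we drop the superscript $\eps$. Implicit constants may depend on $T$, $h$, $(f_0,G_0)$ and the test functions, but not on $\eps$. We write $z=(t,x)$ and $\|\cdot\|_\Omega:=\|\cdot\|_{L^2(\Omega)}$. Assume that $|x|\le r_0$ on the support of $f_0$. Then $f$ vanishes unless
\[ z\in Q:=[0,T]\times B_*,\qquad B_*:=\{|x|\le r_0+T\}. \]
Let $(X,P)(t)$ be the characteristic of \eqref{e:Veps} issued from $\zeta\in\RR^6$. This flow preserves the volume and transports $f_0$.

\begin{prop}[Consistency and equicontinuity]\label{p:weak}
Let $\bar\cE:=1+\sup_{t\le T}\EE\,\cE(t)$. For all test functions $\varphi$, all $\psi\in C_c^\infty(\RR^3)$ and all $0\le s\le t\le T$, we have
\begin{gather}
\EE\,|\Res(\varphi)|\lesssim\eps\,\bar\cE,\label{e:res}\\
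\EE\int f_0\,|\psi(P(t))-\psi(P(s))|\,d\zeta\lesssim(t-s)^{1/7}\,\bar\cE.\label{e:mod}
\end{gather}
\end{prop}

\noindent Subsection \ref{ss:pre} sets up the correctors. Subsection \ref{ss:two} computes their mean and controls their fluctuations. The proof is completed in Subsection \ref{ss:pfweak}.

\subsection{Prerequisites}\label{ss:pre}

\subsubsection{Smooth solutions and causality}\label{p:smooth}
We use the following result \cite[Theorem 1.1]{OAI}.

\smallskip
\noindent\emph{Data as in Assumption \ref{a:data} generate a unique global classical solution of \eqref{e:V}-\eqref{e:M}. On each $[0,T]$, it is $C^\infty$, the field belongs to $C([0,T];L^2)$, and $f$ has compact support.}
\smallskip

\noindent Let $R$ be any smooth vacuum solution. Both components of $R(0)$ are curls of smooth potentials, given by the Poincar\'e formula. Multiply these potentials by a fixed compactly supported cutoff, equal to $1$ near $\{|x|\le r_0+2T\}$. The new curls generate a vacuum solution $\tilde R$, compactly supported in $x$, with $\tilde R=R$ on $Q$. Apply the quoted result to $(f_0,G_0+\tilde R(0))$, and subtract $\tilde R$ from the field. This gives a smooth solution $(f,G)$ of \eqref{e:M} and \eqref{e:Veps}, with $G\in C([0,T];L^2)$.

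\noindent For $z=(t,x)$, let $\cF_z$ be the completed $\sigma$-algebra generated by the restriction of $W$ to
\[ \mathbb D_z:=\{(u,\sigma)\,;\ \delta u\le t-\omega\cdot x\}. \]

\begin{lem}[Causality]\label{l:causal}
The restriction of $(f,G,R)$ to the backward light cone of $z$ is $\cF_z$-measurable. So is the backward characteristic issued from $(z,p)$, for each $p$.
\end{lem}

\begin{proof}
If $|x-y|\le t-s$, then $s-\omega\cdot y\le t-\omega\cdot x$ for all $\omega$. Since $h$ vanishes for $r\le0$, the field $R$ does not change in the cone when $W$ is replaced by $\one_{\mathbb D_z}W$. Let $(f',G')$ be the solution after this replacement. In the cone, we have
\[ \bigl(\partial_t+v\cdot\nabla_x+(K_G+K_R)\cdot\nabla_p\bigr)(f-f')=-K_{G-G'}\cdot\nabla_pf' . \]
Both $f$ and $f'$ are smooth with compact support. Hence the quantity
\[ \int_{|y-x|\le t-s}\Bigl(\int|f-f'|^2dp+|G-G'|^2\Bigr)(s,y)\,dy \]
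obeys a linear Gr\"onwall inequality, and it vanishes. The same estimate gives uniqueness. The solution is a Borel function of the truncated data, by the Lusin-Souslin theorem applied to the continuous injective map which sends a smooth solution to its data. Thus $(f',G')$ is $\cF_z$-measurable. Finally, backward characteristics stay in the cone.
\end{proof}

\subsubsection{Reminders on Wiener integrals}
A \emph{kernel} of order $n$ is a function $g(p;r,\sigma)$ of $p\in\RR^3$, $r\in\RR^n$ and $\sigma\in\Sigma^n$, compactly supported in $r$. We denote by $\|g\|$ its $L^2$-norm in $(r,\sigma)$. Let $I_n[g](z,p)$ be the multiple Wiener integral of
\[ (u_i,\sigma_i)_{i\le n}\longmapsto g(p;r,\sigma),\qquad r_i=\delta^{-1}(t-\omega_i\cdot x)-u_i . \]
It is stationary in $z$, and it is smooth in $(z,p)$ when $g$ is smooth. We use the following standard facts \cite[Chapter 1]{Nu}:
\begin{equation}\label{e:wiener}
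\|I_n[g]\|_{L^q(\Omega)}\le C_{n,q}\,\|I_n[g]\|_\Omega\le C'_{n,q}\,\|g\|\quad(q<\infty),\qquad\EE\bigl[I_n[g]\,\big|\,\cF_z\bigr]=I_n\bigl[g\,\one_{[0,\infty[^n}(r)\bigr].
\end{equation}
We call $g$ \emph{fresh} when it vanishes for $r\in[0,\infty[^n$. In that case $\EE[I_n[g]\,|\,\cF_z]=0$.

\noindent Since $e+v\times(\omega\times e)=\kappa e+(e\cdot v)\,\omega$, we find that
\begin{equation}\label{e:KR}
K_R=\eps^{-3}I_1[\kappa\,h'\,V_\sigma],\qquad V_\sigma(p):=e_\sigma+\frac{e_\sigma\cdot v}{\kappa}\,\omega,\qquad\kappa:=1-\omega\cdot v .
\end{equation}
We identify $V_\sigma$ with the derivation $V_\sigma\cdot\nabla_p$. We abbreviate $V_i:=V_{\sigma_i}$ and $h_i:=h(r_i,\omega_i)$. Introduce
\[ \sL:=\delta\,(\partial_t+v\cdot\nabla_x),\qquad\sK:=\eps^3K_R\cdot\nabla_p,\qquad L:=\sum_i\kappa_i\,\partial_{r_i}. \]
Then $\sL I_n[g]=I_n[Lg]$, while the product formula for Wiener integrals gives
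\begin{equation}\label{e:prod}
\sK I_n[g]=I_{n+1}\bigl[\kappa_{n+1}h'_{n+1}V_{n+1}g\bigr]+\sum_{i=1}^nI_{n-1}\Bigl[\int\kappa_i\,h_i'\,V_ig\ dr_i\,d\sigma_i\Bigr].
\end{equation}

\subsubsection{The correctors}\label{p:corr}
Fix a smooth function $\chi$ equal to $0$ on $]-\infty,-1]$ and to $1$ on $[0,\infty[$. For $\ell\ge0$, let $\chi_\ell(r):=\prod_i\chi(r_i+\ell)$. For a kernel of order $n\ge1$ supported in $[-\ell-1,1]^n$, and with $\vec\kappa:=(\kappa_1,\dots,\kappa_n)$, define
\[ Jg:=\chi_\ell\int_0^\infty g(r+s\vec\kappa)\,ds,\qquad Mg:=g+LJg=(1-\chi_\ell)\,g+(L\chi_\ell)\int_0^\infty g(r+s\vec\kappa)\,ds . \]
Both kernels are supported in $[-\ell-1,1]^n$, and $Mg$ is fresh. For a finite sum $Y=\EE Y+\sum_{n\ge1}I_n[g_n]$, put $JY:=\sum I_n[Jg_n]$ and $MY:=\sum I_n[Mg_n]$. Thus $\sL JY+Y=\EE Y+MY$. Given a smooth function $\varphi(p)$, we set
\begin{equation}\label{e:corr}
\varphi_1:=-I_1[h\,V_\sigma\varphi],\qquad\varphi_{j+1}:=J\sK\varphi_j,\qquad m_{j+1}:=M\sK\varphi_j\qquad(j=1,2,3).
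\end{equation}
Because $\int hh'\,dr=0$, we have
\begin{equation}\label{e:gphi}
\sK\varphi_1=I_2[g_\varphi],\qquad g_\varphi:=-\kappa_2\,h_1\,h_2'\,V_2V_1\varphi .
\end{equation}
Hence $\EE\,\sK\varphi_1=0$. Also $\EE\,\sK\varphi_2=0$, since $\sK\varphi_2$ has only the orders $1$ and $3$. It follows that
\begin{equation}\label{e:cascade}
\begin{gathered}
\sL\varphi_1+\sK\varphi=0,\qquad\sL\varphi_2+\sK\varphi_1=m_2,\qquad\sL\varphi_3+\sK\varphi_2=m_3,\\
\sL\varphi_4+\sK\varphi_3=\EE\,\sK\varphi_3+m_4 .
\end{gathered}
\end{equation}
This construction does not use the special form of the vector fields $V_\sigma$.

\subsection{Two lemmas on the correctors}\label{ss:two}

\subsubsection{The mean}

\begin{lem}[Identification of the diffusion]\label{l:D}
We have $\EE\,\sK\varphi_3=\nabla_p\cdot(D\nabla_p\varphi)$. The matrix $D$ is smooth, bounded, and positive definite at every $p$.
\end{lem}

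\begin{proof}
Take $\psi\in C_c^\infty(\RR^3)$, with first corrector $\psi_1$. The operator $\sK$ is skew-symmetric for $dp$, because $\nabla_p\cdot K_R=0$. The operator $\sL$ is skew-symmetric for $\PP$, by stationarity. Moreover $\EE[\psi_1m_3]=0$, since $\psi_1$ is $\cF_z$-measurable. By \eqref{e:cascade},
\[ \EE\!\int\psi\,\sK\varphi_3\,dp=\EE\!\int(\sL\psi_1)\,\varphi_3\,dp=\EE\!\int\psi_1\,(\sK\varphi_2-m_3)\,dp=-\int\EE[(\sK\psi_1)\,\varphi_2]\,dp . \]
Let $\mathcal C_i(s):=\int h(r,\omega_i)\,h(r+s,\omega_i)\,dr$, which is even. The two pairings of $g_\psi$ with $Jg_\varphi$ give
\begin{multline*}
\EE[(\sK\psi_1)\,\varphi_2]=-\iint\!\!\int_0^\infty(V_2V_1\psi)\,\Bigl(\kappa_2^2\,\mathcal C_1(\kappa_1s)\,\mathcal C_2''(\kappa_2s)\,V_2V_1\varphi\\
+\kappa_1\kappa_2\,\mathcal C_1'(\kappa_1s)\,\mathcal C_2'(\kappa_2s)\,V_1V_2\varphi\Bigr)\,ds\,d\sigma_1d\sigma_2 .
\end{multline*}
By Parseval's identity,
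\begin{equation}\label{e:Gamma}
\kappa_1\kappa_2\int_0^\infty\mathcal C_1'(\kappa_1s)\,\mathcal C_2'(\kappa_2s)\,ds=\Gamma .
\end{equation}
Integrate the first term by parts, using $\mathcal C_2'(0)=0$, and then symmetrize in $(\sigma_1,\sigma_2)$. We get
\[ \EE[(\sK\psi_1)\,\varphi_2]=\frac12\iint\Gamma\ [V_2,V_1]\psi\ [V_2,V_1]\varphi\ d\sigma_1d\sigma_2 . \]
To compute the bracket, use the Minkowski product $\langle\cdot,\cdot\rangle$ of signature $(-+++)$, and put
\[ \mathbf p:=(\gamma,p),\qquad\lambda:=\gamma\kappa=\gamma-\omega\cdot p,\qquad\mathbf n:=(1,\omega)/\lambda,\qquad\mathbf V:=(0,e_\sigma)+(e_\sigma\cdot p)\,\mathbf n . \]
The vector $\mathbf V$ is tangent to the mass shell $\langle\mathbf p,\mathbf p\rangle=-1$, and its spatial part is $V_\sigma$. For a tangent vector $\mathbf w$, we have $\partial_{\mathbf w}\mathbf n=\langle\mathbf n,\mathbf w\rangle\,\mathbf n$. Therefore
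\begin{equation}\label{e:dV}
\partial_{\mathbf w}\mathbf V=\langle\mathbf V,\mathbf w\rangle\,\mathbf n,\qquad[V_2,V_1]=\langle\mathbf V_1,\mathbf V_2\rangle\,\Bigl(\frac{\omega_1}{\lambda_1}-\frac{\omega_2}{\lambda_2}\Bigr).
\end{equation}
The tangent space is Euclidean. In it, $e\mapsto\mathbf V$ is an isometry from $\omega^\perp$ onto the plane orthogonal to the unit vector $\mathbf n-\mathbf p$. Also $\langle\mathbf n_1-\mathbf p,\mathbf n_2-\mathbf p\rangle=\cos\Theta$. The sum of $\langle\mathbf V_1,\mathbf V_2\rangle^2$ over $j_1,j_2$ is the trace of the product of the projections on two such planes, namely $1+\cos^2\Theta$. This yields \eqref{e:D}.

\noindent By \eqref{e:Gamma}, the function $\Gamma$ is smooth and $\Gamma\lesssim\min(\kappa_1,\kappa_2)$. As $\kappa\ge1/(2\gamma^2)$, the matrix $D$ is bounded. There is a non-empty open set $O\subset\Sp$ on which $h(\cdot,\omega)\not\equiv0$. Since $\hat h$ is analytic in $\nu$, we have $\Gamma>0$ on $O\times O$. The points $\omega/\kappa$ with $\omega\in O$ fill an open part of the ellipsoid $\{k\,;\,|k|-v\cdot k=1\}$. They do not lie in a plane, and so $D>0$.
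\end{proof}

\subsubsection{The fluctuations}

\begin{lem}[Self-averaging]\label{l:self}
Let $g(z,p;r,\sigma)$ be a bounded deterministic kernel of order $n$, supported in $r\in[-\ell-1,1]^n$ and in a compact set of momenta. Put $U(z):=\int f\,I_n[g]\,dp$.
\begin{itemize}
\item[a)] If $g$ is fresh, then $\|\int_QU\,dz\|_\Omega\lesssim\delta^{1/2}\sup_{z,p}\|g\|$.
\item[b)] If $n=2$ and $g$ vanishes unless $r_1<0$ and $r_2<0$, then $\|\int_QU\,dz\|_\Omega\lesssim\delta^{3/4}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\delta':=(\ell+1)\,\delta$.

\noindent a) By Lemma \ref{l:causal}, we have $\EE[U(z)\,|\,\cF_z]=0$, and $U(t,x)$ is $\cF_{(t+\delta',x)}$-measurable. Thus $U(t,x)$ and $U(t',x)$ are orthogonal when $|t-t'|\ge\delta'$. As $f$ is bounded, $\|U(z)\|_\Omega\lesssim\sup\|g\|$. Integrate in $t$, and then use Minkowski's inequality in $x$.

\noindent b) Let $b\in\,]0,1]$. By a), the part of $g$ where $|\omega_1-\omega_2|\le b$ contributes $O(\delta^{1/2}b)$. We now assume that $|\omega_1-\omega_2|>b$ wherever $g\ne0$.

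\noindent The chaos kernels of $f(z,p)$ live on powers of $\mathbb D_z$. The kernel of $I_2[g]$ lives on the square of the disjoint layer
\[ \mathbb L_z:=\{(u,\sigma)\,;\ t<\delta u+\omega\cdot x\le t+\delta'\}. \]
Their product has no contraction. So $U(z)$ has a chaos expansion with symmetric kernels $U_k(z;y)$, where $y=(u_i,\sigma_i)_{i\le k}$, which have the following property. They vanish unless all the points of $y$ lie in $\mathbb D_z\cup\mathbb L_z$, and two of them lie in $\mathbb L_z$ with directions at distance more than $b$. For fixed $y$, let $Z_y$ be the set of $z\in Q$ satisfying this condition. We claim that, uniformly in $k$ and $y$,
\begin{equation}\label{e:Zy}
|Z_y|\lesssim\delta^2\,b^{-2}.
\end{equation}
The function $\Xi(x):=\max_i\,(\delta u_i+\omega_i\cdot x)$ is convex and $1$-Lipschitz. If $(t,x)\in Z_y$, then $t\in[\Xi(x)-\delta',\Xi(x)]$. Moreover, two indices $i,j$ realize the maximum up to $\delta'$, with $(\omega_i-\omega_j)\cdot\mathbf e>b/2$ for one of the three basis vectors $\mathbf e$. With $a:=8\delta'/b$, this implies
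\[ \Xi(x+a\mathbf e)+\Xi(x-a\mathbf e)-2\,\Xi(x)\ge ab/2-2\delta'=ab/4 . \]
The left side is non-negative everywhere, and its integral on any line parallel to $\mathbf e$ is at most $2a^2$. On such a line, the inequality can therefore hold only on a set of length at most $8a/b=64\,\delta'/b^2$. This proves \eqref{e:Zy}. By the Cauchy-Schwarz inequality,
\[ \Bigl\|\int_QU\,dz\Bigr\|_\Omega^2=\sum_kk!\int\Bigl|\int_{Z_y}U_k(z;y)\,dz\Bigr|^2dy\lesssim\frac{\delta^2}{b^2}\int_Q\|U(z)\|_\Omega^2\,dz\lesssim\frac{\delta^2}{b^2}. \]
It remains to choose $b=\delta^{1/4}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:weak}}\label{ss:pfweak}

We apply \eqref{e:corr} to $\varphi(z,\cdot)$, taking $\ell:=4\max\gamma^2$ over the support of $\varphi$. The kernels now depend on $z$ as a parameter. Call $\varphi_j'$ the result of applying $\partial_t+v\cdot\nabla_x$ to this parameter in $\varphi_j$. With $\tilde\varphi:=\varphi+\sum_{j=1}^4\eps^j\varphi_j$, we deduce from \eqref{e:cascade} and Lemma \ref{l:D} that
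\begin{multline}\label{e:pert}
\bigl(\partial_t+v\cdot\nabla_x+(K_G+K_R)\cdot\nabla_p\bigr)\tilde\varphi=\partial_t\varphi+v\cdot\nabla_x\varphi+K_G\cdot\nabla_p\varphi+\nabla_p\cdot(D\nabla_p\varphi)\\
+\eps^{-2}m_2+\eps^{-1}m_3+m_4+\eps\,\sK\varphi_4+\sum_{j=1}^4\eps^j\,(\varphi_j'+K_G\cdot\nabla_p\varphi_j).
\end{multline}
Test \eqref{e:Veps} against $\tilde\varphi$. All the correctors are supported in the support of $\varphi$, and their moments are bounded uniformly in $\eps$. Hence the initial correctors and the last two terms of \eqref{e:pert} contribute $O(\eps\,\bar\cE)$ in $L^1(\Omega)$. By Lemma \ref{l:self} a), the terms $\eps^{-1}m_3$ and $m_4$ contribute $O(\eps^{-1}\delta^{1/2})=O(\eps)$.

\noindent The kernel of $m_2$ is $(L\chi_\ell)\int_0^\infty g_\varphi(r+s\vec\kappa)\,ds$. Where it is not zero, one of the $r_i$ is at most $-\ell$, and $r+s\vec\kappa\in\,]0,1[^2$ for some $s$. Then $s\ge\ell/2$, so that $r_j<1-\ell\kappa_j/2\le0$ for both values of $j$. By Lemma \ref{l:self} b), the term $\eps^{-2}m_2$ contributes $O(\eps^{-2}\delta^{3/4})=O(\eps)$. This proves \eqref{e:res}.

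\smallskip
\noindent Now fix $s$ and $\psi$, and let $\tau:=t-s$. Let $\bar f$ solve the linear equation \eqref{e:Veps}, with the same fields, from $\bar f(s)=\psi f(s)$. By Lemma \ref{l:causal}, $\bar f(z,p)$ is $\cF_z$-measurable after the time $s$. Integrate \eqref{e:pert} on $[s,t]$ against $\bar f$, with $\varphi=\psi(p)$. The terms $m_j$ disappear in expectation. Therefore
\[ \Bigl|\EE\iint(\bar f(t)-\bar f(s))\,\psi\Bigr|\lesssim(\eps+\tau)\,\bar\cE . \]
The same bound holds with $(f,\psi^2)$ in place of $(\bar f,\psi)$. On the other hand,
\[ \int f_0\,|\psi(P(t))-\psi(P(s))|^2d\zeta=\iint(f(t)-f(s))\,\psi^2-2\iint(\bar f(t)-\bar f(s))\,\psi . \]
So the left side of \eqref{e:mod} is $O((\eps+\tau)^{1/2}\bar\cE)$. It is also at most
\[ \EE\int_s^t\!\!\iint f\,|K_G+K_R|\,|\nabla\psi|\lesssim\eps^{-3}\,\tau\,\bar\cE . \]
Use the first bound if $\eps\le\tau^{2/7}$, and the second one otherwise. \qed

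\section{The control of the energy}\label{s:energy}

\begin{prop}[Bounded absorption]\label{p:energy}
We have $\bar\cE\lesssim1$.
\end{prop}

\noindent Together with \eqref{e:res}, this gives \eqref{e:quant}. After some preparations (Subsection \ref{ss:prep}), we study large momenta (Subsection \ref{ss:large}). Proposition \ref{p:energy} is proved in Subsection \ref{ss:pfen}, and Theorem \ref{t:main} in Subsection \ref{ss:pfmain}. Throughout, we use
\[ \alpha:=10^{-2},\qquad\eta:=10^{-4},\qquad\theta:=\eps^{1+\alpha},\qquad\Lambda:=(\gamma/\eps)^\eta,\qquad w_0:=\min\bigl(1,(\gamma\theta)^{-1}\bigr). \]
An event is called \emph{overwhelming} when its complement has probability $O(\eps^q)$ for every $q$.

\subsection{Preparatory work}\label{ss:prep}

\subsubsection{Elementary bounds}\label{p:elem}
For $0\le f\le\|f_0\|_\infty$ and any $N>0$, we have $\int f\gamma^{-1}dp\lesssim N^2+N^{-2}\int\gamma f\,dp$. Optimizing in $N$, we get
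\begin{equation}\label{e:bath}
\Bigl\|\int\frac{f(t)}\gamma\,dp\Bigr\|_{L^2_x}^2\lesssim\cE(t).
\end{equation}
The identity $2\kappa=|\omega-v|^2+\gamma^{-2}$ gives
\begin{equation}\label{e:kappa}
\gamma^{-1}\lesssim\kappa^{1/2},\qquad|e_\sigma\cdot v|\lesssim\kappa^{1/2},\qquad|V_\sigma|\lesssim\kappa^{-1/2},\qquad|\{\omega\,;\,\kappa\le a\}|\lesssim a .
\end{equation}
Recall that $\lambda=\gamma\kappa$. A direct computation shows that $\int\lambda^{-2}d\omega=4\pi$. With the last bound of \eqref{e:kappa}, we find that
\begin{equation}\label{e:mu}
\mu:=\lambda^{-1}\,\one_{\{\kappa\ge\theta^2\}}\qquad\text{satisfies}\qquad\|\mu\|_{L^2(\Sigma)}\lesssim w_0 .
\end{equation}

\subsubsection{Two useful tools}

\begin{lem}[From moments to uniform bounds]\label{l:sup}
Let $C\ge1$. Let $w(p)\ge(\eps/\gamma)^C$ be a weight such that $w(p)\lesssim w(p')$ for $|p-p'|\le2$. Let $Y(z,p)$ be a sum of smooth Wiener integrals of bounded order, with $\|Y\|_\Omega\lesssim w$ and $\|\nabla_{z,p}Y\|_\Omega\lesssim(\gamma/\eps)^C$. Then $Z:=\sup_{Q\times\RR^3}|Y|/(w\Lambda)$ has moments of all orders, bounded uniformly in $\eps$, and the event $\{Z\le1\}$ is overwhelming.
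\end{lem}

\begin{proof}
For dyadic $N\ge1$, cover $Q\times\{N\le\gamma\le2N\}$ by $O((N/\eps)^{C'})$ cubes of side $(\eps/N)^{2C}$. For $q>7$, Morrey's inequality and \eqref{e:wiener} give $\EE\sup|Y|^q\lesssim w^q$ on each cube. Thus $\EE Z^q\lesssim\sum_N(N/\eps)^{C'-\eta q}\lesssim\eps^{\eta q-C'}$ for all large $q$.
\end{proof}

\noindent The second tool is deterministic. Let $\Delta_k$, for $k=1,2,4,\dots$, be the Littlewood-Paley projections in $x$, where $\Delta_1$ is the low frequency block.

\begin{lem}[Averaging along trajectories]\label{l:avg}
Fix $t_1\le T$ and $N\ge1$. Let $\psi(p)$ be bounded and supported in $\{\gamma\le2N\}$. With $\Psi:=(\psi,\psi v)$, set
\[ \osc(\tau):=\frac1\tau\int_0^\tau\Bigl(I(s)+\frac1\tau\int_0^sI(s')\,ds'\Bigr)ds+\tau\sup_{t\le t_1}\iint f(t)\,|\psi|, \]
\[ I(s):=\int_{s\le t\le t_1}\int f_0\,|\Psi(P(t))-\Psi(P(t-s))|\,d\zeta\,dt . \]
For $k\ge2$ and $\tau>0$, we can write $\Delta_k\rho_\psi[f]=\rho'+\rho''$ on $[0,t_1]\times\RR^3$, where
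\[ \|\rho'\|_{L^2}\lesssim(k\tau)^{-1/2}N^{3/2}\,\|f\psi\|_{L^2([0,t_1]\times\RR^6)},\qquad\|\rho''\|_{L^1}\lesssim(1+k\tau)\,\osc(\tau). \]
The constants do not depend on $\psi$, $N$ or $t_1$.
\end{lem}

\begin{proof}
Extend $f$ by zero outside $[0,t_1]$, and put
\[ \rho':=\Delta_k\ \frac1\tau\int_0^\tau\!\!\int(f\psi)(t-s,x-sv,p)\,dp\,ds . \]
In the Fourier variables $(\nu,\xi)$ dual to $(t,x)$, the average in $s$ is a multiplier bounded by $C(1+\tau|\nu+\xi\cdot v|)^{-1}$. In polar coordinates, we see that
\[ \int_{\gamma\le2N}\frac{dp}{(1+\tau|\nu+\xi\cdot v|)^2}\lesssim\int_0^{2N}\frac{|p|^2\,d|p|}{\tau|\xi|\,|v|}\lesssim\frac{N^3}{\tau|\xi|}. \]
The first bound follows from the Cauchy-Schwarz inequality in $p$.

\noindent Let $\mathcal K$ be the kernel of $\Delta_k$, so that $\|\mathcal K\|_{L^1}\lesssim1$ and $\|\nabla\mathcal K\|_{L^1}\lesssim k$. The function $\rho''(t,x)$ is the average over $s\in[0,\tau]$ of
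\[ \int f_0\,\Bigl[\psi(P(t))\,\mathcal K\bigl(x-X(t)\bigr)-\one_{\{t\ge s\}}\,\psi(P(t-s))\,\mathcal K\bigl(x-X(t-s)-s\,v(P(t-s))\bigr)\Bigr]\,d\zeta . \]
The times $t<s$ contribute the last term of $\osc(\tau)$. For $t\ge s$, the $L^1_x$-norm of the bracket is at most a constant times
\[ |\psi(P(t))-\psi(P(t-s))|+k\int_0^s|\psi(P(t-s))|\,\bigl|v(P(t-s+s'))-v(P(t-s))\bigr|\,ds' . \]
Since $|\psi(p)|\,|v(p')-v(p)|\le2\,|\Psi(p')-\Psi(p)|$, integration gives the second bound.
\end{proof}

\subsection{Estimates at large momenta}\label{ss:large}

Fix a smooth $\beta_0$ with values in $[0,1]$, equal to $0$ on $]-\infty,1]$ and to $1$ on $[2,\infty[$. Let $\beta:=\beta_0(\kappa/\theta^2)$. We split $K_R=K^\flat+K^\sharp$, where $K^\flat$ is given by \eqref{e:KR} with $V_\sigma$ replaced by $V^\flat_\sigma:=\beta V_\sigma$. By \eqref{e:kappa},
\begin{equation}\label{e:sharp}
\|K_R\|_\Omega+\|K^\flat\|_\Omega\lesssim\eps^{-3},\qquad\|K^\sharp\|_\Omega\lesssim\eps^{-3}\theta^2,\qquad K^\sharp=0\ \text{ if }\ \gamma\le(2\theta)^{-1}.
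\end{equation}
Until the end of Subsection \ref{ss:pfen}, the symbols $\varphi_j$ and $m_j$ refer to the construction of Paragraph \ref{p:corr} with
\[ \varphi=\gamma,\qquad\ell=0,\qquad V^\flat_\sigma\ \text{ in place of }V_\sigma,\qquad\sK^\flat:=\eps^3K^\flat\cdot\nabla_p\ \text{ in place of }\sK . \]

\subsubsection{Study of the correctors of $\gamma$}

\begin{lem}[Bounds uniform in $p$]\label{l:symb}
We have $\|\varphi_1\|_\Omega\lesssim1+|\ln\eps|^{1/2}$ and $\|m_2\|_\Omega\lesssim\gamma^{-1}$, as well as
\[ \|\varphi_2\|_\Omega+\|\varphi_3\|_\Omega+\|m_3\|_\Omega+\sum_{j=1}^3\|\nabla_p\varphi_j\|_\Omega\lesssim w_0 . \]
\end{lem}

\begin{proof}
Give $\RR^3_p$ the hyperbolic metric $\mathfrak g=|dp|^2-(v\cdot dp)^2$ of the mass shell, with connection $\nabla$. The Euclidean gradient of a function is bounded by the $\mathfrak g$-norm of its differential. For a tensor $A$ and a weight $w$ independent of $r$, write $A=\cO(w)$ when each derivative $\partial_r^a\nabla^kA$, including $A$ itself, has $\mathfrak g$-norm at most $C_{a,k}\,w$, uniformly in $(p,r,\sigma,\eps)$. This notation is compatible with products and derivatives.

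\smallskip
\noindent$\bullet$ \emph{Basic symbols.} A linear function $l$ of $(\gamma,p)$ satisfies $\nabla^2l=l\,\mathfrak g$. Hence $\nabla d\ln\gamma=\mathfrak g-(d\ln\gamma)^{\otimes2}$. As $|d\ln\gamma|_{\mathfrak g}=|v|$, induction gives $d\ln\gamma=\cO(1)$. For $a\in\RR^3$, the function $\gamma\,a\cdot v$ is linear, and so
\[ \nabla d(a\cdot v)=-d(a\cdot v)\otimes d\ln\gamma-d\ln\gamma\otimes d(a\cdot v). \]
The inverse metric is $I+p\otimes p$, which gives $|d(a\cdot v)|_{\mathfrak g}^2=\gamma^{-2}(|a|^2-(a\cdot v)^2)$. Taking $a=\omega$ and $a=e_\sigma$, we obtain by induction
\[ d\kappa=\cO(\kappa^{1/2}/\gamma),\qquad d(e_\sigma\cdot v)=\cO(1/\gamma). \]
With \eqref{e:kappa}, it follows that
\[ d\ln\kappa=\cO(1),\qquad\beta=\cO(1),\qquad d\beta=\cO(\kappa^{1/2}\mu),\qquad\frac{e_\sigma\cdot v}\kappa=\cO(\kappa^{-1/2}),\qquad d\Bigl(\frac{e_\sigma\cdot v}\kappa\Bigr)=\cO(\lambda^{-1}). \]
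A direct computation shows that $V_\sigma\gamma=e_\sigma\cdot v/\kappa$ and $V_\sigma=\lambda\,(I+p\otimes p)\,\nabla_p(e_\sigma\cdot v/\kappa)$. Thus, with $b:=V^\flat_\sigma\gamma$, we have
\[ V^\flat_\sigma=\cO(1),\qquad|b|\lesssim\kappa^{-1/2}\,\one_{\{\kappa\ge\theta^2\}},\qquad db=\cO(\mu). \]
Since $\varphi_1=-I_1[hb]$, the two bounds for $\varphi_1$ follow from \eqref{e:kappa} and \eqref{e:mu}.

\smallskip
\noindent$\bullet$ \emph{Second order.} Let $c:=V_2^\flat b_1=\cO(\mu_1)$ and $\varsigma:=\kappa_1/\kappa_2$. By \eqref{e:gphi},
\[ \varphi_2=-I_2[\chi_0Hc],\qquad m_2=-I_2[(L\chi_0)Hc],\qquad H:=\int_0^\infty h(r_1+s\varsigma,\omega_1)\,h'(r_2+s,\omega_2)\,ds . \]
For $r_1,r_2\ge-1$, only $s\le2\min(1,\varsigma^{-1})$ contributes. In particular $s\varsigma\le2$, so that the derivatives $\varsigma\partial_\varsigma$ cost nothing. Also $d\ln\varsigma=\cO(1)$. On this set, with one integration by parts for the second formula, we get
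\begin{equation}\label{e:H}
\begin{gathered}
H=\cO\bigl(\min(1,\varsigma^{-1})\bigr),\\
H+h_1h_2=-\varsigma\int_0^\infty h'(r_1+s\varsigma,\omega_1)\,h(r_2+s,\omega_2)\,ds=\cO\bigl(\min(1,\varsigma)\bigr).
\end{gathered}
\end{equation}
So the kernel of $\varphi_2$ is $\cO(\mu_1)$, and \eqref{e:mu} applies. On the support of $L\chi_0$, we have $h_1h_2=0$. The kernel of $m_2$ is therefore bounded by
\[ C\,(\kappa_1+\kappa_2)\min(\varsigma,\varsigma^{-1})\,\mu_1\lesssim\kappa_1\mu_1\le\gamma^{-1}. \]

\smallskip
\noindent$\bullet$ \emph{Third order.} We compute $\sK^\flat\varphi_2$ by \eqref{e:prod}. The kernel of order three is $\cO(\kappa_3\mu_1)$. In the contraction of the second variable, we may replace $H$ by $H+h_1h_2$, since $\int h_2h_2'\,dr_2=0$. By \eqref{e:H}, the result is $\cO(\kappa_1\mu_1)$. The contraction of the first variable is $\cO(\int\kappa_1\varsigma^{-1}\mu_1\,d\sigma_1)=\cO(\kappa_2w_0)$.

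\noindent Each of these kernels $g$ has the form $\cO(\bar\kappa\,w)$, where $\bar\kappa$ is the sum of the $\kappa_i$ over its $n$ variables and $\|w\|_{L^2(\Sigma^n)}\lesssim w_0$. Now
\[ Jg=\frac{\chi_0}{\bar\kappa}\int_0^{2n}g(r+s\,\vec\kappa/\bar\kappa)\,ds,\qquad\kappa_i/\bar\kappa=\cO(1). \]
Hence $Jg=\cO(w)$, and then $Mg=g+LJg=\cO(w)$. This gives the bounds for $\varphi_3$ and $m_3$.
\end{proof}

\noindent Set $\Phi:=\eps\varphi_1+\eps^2\varphi_2+\eps^3\varphi_3$ and $\mathcal Y:=I_1[hV_\sigma]$. By \eqref{e:kappa}, we have $\|\mathcal Y\|_\Omega^2\lesssim1+\ln\gamma$. By \eqref{e:dV}, we have $|\nabla_pV_\sigma|\lesssim\lambda^{-1}$, so that $\|\nabla_p\mathcal Y\|_\Omega\lesssim1$. All the derivatives of our kernels are bounded by powers of $\gamma/\eps$. Lemma \ref{l:sup} thus provides an overwhelming event $\Omega_1$ on which, throughout $Q\times\RR^3$,
\begin{equation}\label{e:good}
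\begin{gathered}
|\Phi|\lesssim\eps^{1/2}\Lambda,\qquad|\nabla_p\Phi|\lesssim\eps w_0\Lambda,\qquad|\nabla_p\varphi_3|+|\nabla_p\mathcal Y|\lesssim\Lambda,\qquad|\mathcal Y|\lesssim\Lambda^2,\\
|K_R|+|K^\flat|\lesssim\eps^{-3}\Lambda,\qquad|K^\sharp|\lesssim\eps^{-3}\theta^2\Lambda .
\end{gathered}
\end{equation}

\subsubsection{Study of the density of fast particles}
By \eqref{e:bath}, the density of the particles with $\gamma\sim N$ is $O(N\cE^{1/2})$ in $L^2$. We need a better power of $N$. Let $\cE^*(t):=1+\sup_{s\le t}\cE(s)$ and $N_0:=\eps^{-1+\alpha}$.

\begin{lem}[Gain by dispersion]\label{l:disp}
On $\Omega_1$, for all $t_1\le T$ and $N\ge N_0$, we have
\[ \Bigl\|\int_{N/2\le\gamma\le N}f\,dp\Bigr\|_{L^2([0,t_1]\times\RR^3)}\lesssim N^{31/32}\,\cE^*(t_1). \]
\end{lem}

\begin{proof}
Write $\cE^*=\cE^*(t_1)$ and $\Lambda_N:=(N/\eps)^\eta$. Since $\eps\,(\partial_t+v\cdot\nabla_x)\mathcal Y=K_R$, along a characteristic we have
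\[ \frac d{dt}\,(P-\eps\mathcal Y)=K_G-\eps\,(K_G+K_R)\cdot\nabla_p\mathcal Y . \]
Consider an interval $\mathcal I$ of length at most $\tau$ on which $\gamma(P)\in[N/8,4N]$. Using either this identity or $\dot P=K_G+K_R$, together with \eqref{e:good}, we bound the increment of $P$ on $\mathcal I$ by
\begin{equation}\label{e:incr}
C\Lambda_N^2\Bigl(\min(\eps+\eps^{-2}\tau,\ \eps^{-3}\tau)+\int_{\mathcal I}|G|\Bigr)\lesssim\Lambda_N^2\Bigl(\tau^{1/4}+\eps^{-2}\tau+\int_{\mathcal I}|G|\Bigr).
\end{equation}
Here $G$ is evaluated along the trajectory.

\noindent Take $\psi=\psi_*(\gamma/N)$, where $\psi_*$ is smooth, has values in $[0,1]$, is supported in $[1/4,2]$ and equals $1$ on $[1/2,1]$. Then $\Psi=(\psi,\psi v)$ is bounded, with Lipschitz constant $O(1/N)$. Let $s\le\tau$, and suppose that $\Psi(P(t))\neq\Psi(P(t-s))$. At one end of $[t-s,t]$, we have $\gamma\in[N/4,2N]$. Follow the characteristic from that end, until $P$ has moved by $N/8$ or the other end is reached. In both cases, \eqref{e:incr} gives
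\[ |\Psi(P(t))-\Psi(P(t-s))|\lesssim\Lambda_N^2\Bigl(\frac{\tau^{1/4}+\eps^{-2}\tau}{N^2}\,\bigl(\gamma(P(t))+\gamma(P(t-s))\bigr)+\int_{t-s}^t\frac{|G|}{\gamma(P)}\Bigr). \]
Integrate against $f_0$, and use \eqref{e:bath} for the last term. Since $\eps^{-1}\le N^{1.011}$, we have $\Lambda_N^2(1+\eps^{-2}N^{-2})\lesssim N^{1/40}$. We obtain
\[ \osc(\tau)\lesssim\cE^*\,N^{1/40}\,(N^{-2}\tau^{1/4}+\tau). \]
Let $\rho:=\rho_\psi[f]$. We have $0\le\rho\lesssim N^3$, while $\|\rho(t)\|_{L^1}$ and $\|f\psi\|_{L^2}^2$ are $O(\cE^*/N)$. By Bernstein's inequality, the frequencies $k\le N^{5/4}$ of $\rho$ contribute $O(N^{7/8}\cE^*)$ in $L^2$. For $k>N^{5/4}$, apply Lemma \ref{l:avg} with $\tau=k^{-19/20}$. Summing over these $k$, we get
\begin{align*}
\sum_k\|\rho'\|_{L^2}&\lesssim N\,\cE^*\sum_kk^{-1/40}\lesssim N^{31/32}\,\cE^*,\\
\sum_k\|\rho''\|_{L^1}&\lesssim\cE^*N^{1/40}\sum_k\bigl(N^{-2}k^{-3/16}+k^{-9/10}\bigr)\lesssim N^{-11/10}\,\cE^* .
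\end{align*}
Multiply this decomposition of $\rho$ by $\rho$ and integrate. There remains
\[ \|\rho\|_{L^2}^2\lesssim N^{31/32}\,\cE^*\,\|\rho\|_{L^2}+N^{19/10}\,\cE^* . \]
Since $19/10<31/16$, the lemma follows.
\end{proof}

\noindent We apply this to the two weighted densities
\[ S_1:=\int\frac{\Lambda f}\gamma\,dp,\qquad S_2:=\eps\int w_0\Lambda f\,dp . \]
By Lemma \ref{l:disp}, the momenta with $\gamma\ge N_0$ contribute to $\|S_1\|_{L^2}$ at most $C(N_0/\eps)^\eta N_0^{-1/32}\cE^*\lesssim\eps^{3\alpha}\cE^*$. For $\gamma\le N_0$, we have $\Lambda\le\eps^{-2\eta}$, and we use \eqref{e:bath}. Moreover, $\eps w_0\le\eps^\alpha/\gamma$ for $\gamma\le N_0$, and $\eps w_0\le\eps^{-\alpha}/\gamma$ everywhere. On $\Omega_1$, with norms taken on $[0,t]\times\RR^3$, we conclude that
\begin{equation}\label{e:S}
\|S_1\|_{L^2}\lesssim\eps^{-2\eta}\,\cE^*(t)^{1/2}+\eps^{3\alpha}\,\cE^*(t),\qquad\|S_2\|_{L^2}\lesssim\eps^{\alpha/2}\,\cE^*(t).
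\end{equation}

\subsection{Proof of Proposition \ref{p:energy}}\label{ss:pfen}

The work of $G$ on the particles cancels the variation of $\frac12\int|G|^2$. Thus $\cE'=\iint f\,v\cdot K_R$, and
\begin{equation}\label{e:crude}
\cE^*(T)\lesssim1+\sup_Q|R| .
\end{equation}
By Lemma \ref{l:sup}, the right side is $O(\eps^{-4})$ in every $L^q(\Omega)$. So we may assume that $\eps$ is small. Test \eqref{e:Veps} against $\gamma+\Phi$, and use the first line of \eqref{e:cascade}. With $m:=m_2+\eps m_3$, we find
\begin{equation}\label{e:energy}
\cE(t)=\cE(0)+\mathcal M(t)+\mathcal Q(t)+\mathcal R(t),
\end{equation}
where
\begin{gather*}
\mathcal M(t):=\eps^{-2}\int_0^t\!\!\iint f\,m,\qquad\mathcal Q(t):=\int_0^t\!\!\iint f\,\sK^\flat\varphi_3,\\
\mathcal R(t):=\iint f_0\,\Phi(0)-\iint f(t)\,\Phi(t)+\int_0^t\!\!\iint f\,\bigl(K^\sharp\cdot(v+\nabla_p\Phi)+K_G\cdot\nabla_p\Phi\bigr).
\end{gather*}

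\subsubsection{Study of $\mathcal Q$ and $\mathcal R$}
We work on $\Omega_1$. By \eqref{e:sharp} and \eqref{e:good},
\[ |K^\sharp\cdot(v+\nabla_p\Phi)|\lesssim\eps^{-1+2\alpha}\,\Lambda^2\,\one_{\{\gamma\ge(2\theta)^{-1}\}}\lesssim\eps^{2\alpha}\,\gamma . \]
The term containing $K_G$ is at most $C\,\|G\|_{L^2}\|S_2\|_{L^2}$. Also $|\sK^\flat\varphi_3|\lesssim\Lambda^2$. From \eqref{e:S}, H\"older's inequality and the conservation of mass, we get
\begin{equation}\label{e:QR}
|\mathcal R(t)|\lesssim\eps^{\alpha/2}\,\cE^*(t)^{3/2},\qquad|\mathcal Q(t)|\lesssim\eps^{-2\eta}\,\cE^*(t)^{2\eta}.
\end{equation}

\subsubsection{Study of $\mathcal M$}
Let $w:=\gamma^{-1}+\eps w_0$, so that $\|m\|_\Omega\lesssim w$ by Lemma \ref{l:symb}. Put
\[ \tilde m:=m\,\one_{\{|m|\le w\Lambda\}},\qquad m':=\tilde m-\EE[\tilde m\,|\,\cF_z]. \]
Since $\EE[m\,|\,\cF_z]=0$, we have $\EE|m-m'|\le2\,\EE|m-\tilde m|\le C_q\Lambda^{-q}$ for every $q$. Hence $\eps^{-2}\int_Q\int f\,|m-m'|\le1$ on an overwhelming event.

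\noindent Let $U:=\int f\,m'\,dp$ and $S:=S_1+S_2$, both extended by zero for $t>T$. The variable $S(z)$ is finite and $\cF_z$-measurable. We have $|U|\le2S$, and $U(z)$ is centered conditionally on $\cF_z$. By Hoeffding's lemma, for $a>0$,
\[ \EE\bigl[\exp\bigl(aU(z)-2a^2S(z)^2\bigr)\,\big|\,\cF_z\bigr]\le1 . \]
Moreover $U(t,x)$ is $\cF_{(t+\delta,x)}$-measurable. Fix $(s,x)\in[0,\delta[\,\times B_*$, and consider
\[ Z(s,x):=\sup_{n\ge0}\ \sum_{0\le j<n}\,(aU-2a^2S^2)(s+j\delta,x)\ \ge0 . \]
The exponentials of these sums form a supermartingale, so that $\PP(Z(s,x)>y)\le e^{-y}$. Thus $\bar Z:=\delta^{-1}\int_0^\delta\int_{B_*}Z$ has bounded moments, and $\bar Z\le\eps^{-\eta}$ on an overwhelming event. For all $t$, we have
\[ \delta^{-1}\int_0^t\!\!\int(aU-2a^2S^2)\le\bar Z . \]
Choose $a=\eps^{2+5\eta}$. We obtain an overwhelming event $\Omega_2\subset\Omega_1$ on which, for all $t\le T$,
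\begin{equation}\label{e:Mb}
\mathcal M(t)\le1+\eps^{-6\eta}+2\,\eps^{5\eta}\,\|S\|_{L^2([0,t]\times\RR^3)}^2 .
\end{equation}

\subsubsection{Compilation of the estimates}
We work on $\Omega_2$. As long as $\cE^*(t)\le\eps^{-7\eta}$, the bounds \eqref{e:S} give $\|S\|_{L^2}^2\lesssim\eps^{-11\eta}$. Then \eqref{e:energy}, \eqref{e:QR} and \eqref{e:Mb} give $\cE^*(t)\lesssim\eps^{-6\eta}$. The function $\cE^*$ is continuous. For small $\eps$, it follows that $\cE^*(T)\le\eps^{-7\eta}$. By \eqref{e:QR}, we deduce that $|\mathcal R(t)|\lesssim1$ on $\Omega_2$.

\noindent By Lemma \ref{l:sup}, on all of $\Omega$, we have $|m|+|\sK^\flat\varphi_3|\le Z'\Lambda^2$ on $Q\times\RR^3$, where $Z'$ has bounded moments. By \eqref{e:crude}, the integrals defining $\mathcal M(t)$ and $\mathcal Q(t)$, with absolute values inside, are $O(\eps^{-C})$ in $L^2(\Omega)$. By \eqref{e:energy}, so is $\mathcal R(t)$. As $\Omega_2$ is overwhelming, we get $\EE|\mathcal R(t)|\lesssim1$.

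\noindent Next, $\EE\,\mathcal M(t)=0$ by Fubini's theorem, Lemma \ref{l:causal} and the freshness of $m$. Finally, $Y:=\sK^\flat\varphi_3$ has moments bounded uniformly in $(z,p,\eps)$, by Lemma \ref{l:symb}. From
\[ f\,|Y|\le\gamma f+\|f_0\|_\infty\,\gamma^{-4}\,|Y|^5, \]
we infer that $\EE|\mathcal Q(t)|\le\int_0^t\EE\,\cE+C$. Taking the expectation of \eqref{e:energy}, we arrive at $\EE\,\cE(t)\le C+\int_0^t\EE\,\cE(s)\,ds$. Gr\"onwall's lemma concludes the proof. \qed

\subsection{Proof of Theorem \ref{t:main}}\label{ss:pfmain}

It remains to check Definition \ref{d:eff}. For $\psi\in C_c^\infty(\RR^3)$, consider the random variable
\[ A_\psi:=\sum_{k\ge2}k^{1/40}\,\|\Delta_k\rho_\psi[f]\|_{L^1(Q)}+\int_0^T\!\!\int_0^T\!\!\int f_0\,\frac{|\psi(P(t))-\psi(P(s))|}{|t-s|^{9/8}}\,d\zeta\,ds\,dt . \]
By \eqref{e:mod} and Proposition \ref{p:energy}, the second term has bounded expectation, and $\EE\osc(\tau)\lesssim\tau^{1/7}$ for $\tau\le1$. Lemma \ref{l:avg} with $\tau=k^{-15/16}$ gives
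\[ \EE\,\|\Delta_k\rho_\psi[f]\|_{L^1(Q)}\lesssim k^{-1/32}+k^{-1/14}. \]
Hence $\EE A_\psi\lesssim1$.

\noindent Choose a countable family of test functions $\varphi^{(n)}$ such that every test function is a limit in $C^2$ of members of this family having a common compact support. Fix $a\in\,]0,1[$. By Markov's inequality and \eqref{e:quant}, there are constants $C_n$, depending on $a$ but not on $\eps$, such that the event
\[ \Omega_{\eps,a}:=\Bigl\{\int_0^T\cE\,dt\le C_0,\quad A_{\psi_n}\le C_n\ \text{ and }\ |\Res(\varphi^{(n)})|\le C_n\,\eps\ \text{ for all }n\ge1\Bigr\} \]
has probability at least $1-a$.

\begin{lem}[Compactness]\label{l:comp}
Let $\eps_j\to0$, and let $(f_j,G_j)$ be the value of ${\rm U}^{\eps_j}$ at some point of $\Omega_{\eps_j,a}$. Then a subsequence converges for $d$ to an element of $\cW$.
\end{lem}

\begin{proof}
After extraction, $f_j\rightharpoonup f$ weakly-$*$ in $L^\infty$ and $G_j\rightharpoonup G$ weakly in $L^2$. Let $\rho_j:=\rho_{\psi_n}[f_j]$. For each fixed $k\ge1$, the gradients $\nabla_x\Delta_k\rho_j$ are uniformly bounded, and
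\[ \|\Delta_k\rho_j(t)-\Delta_k\rho_j(s)\|_{L^1_x}\lesssim k\,|t-s|+\int f_0\,|\psi_n(P(t))-\psi_n(P(s))|\,d\zeta . \]
So $(\Delta_k\rho_j)_j$ is bounded in $W^{1/8,1}(Q)$, and it is relatively compact in $L^1(Q)$. The first term of $A_{\psi_n}$ controls the large values of $k$. Thus $\rho_j\to\rho_{\psi_n}[f]$ in $L^1(Q)$, which gives the convergence for $d$.

\noindent By density and the bound on the mass, $\int f_j\,\phi\,dp\to\int f\phi\,dp$ in $L^1(Q)$ for every continuous compactly supported $\phi(z,p)$. These functions are uniformly bounded, so that the convergence holds in $L^2(Q)$. We can therefore pass to the limit in $\int f_j\,K_{G_j}\cdot\nabla_p\varphi^{(n)}$. This yields $\Res(\varphi^{(n)})=0$ for all $n$, and then $\Res\equiv0$.

\noindent The bound on $\int_0^T\cE$ passes to the limit. It also shows that $\int f_j\,dp$ and $\int vf_j\,dp$ converge in $L^1(Q)$ to the corresponding moments of $f$. This gives \eqref{e:M} and the conservation of mass. Hence $(f,G)\in\cW$.
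\end{proof}

\noindent In particular $\cW\neq\emptyset$. Suppose that $\PP(d({\rm U}^{\eps_j},\cW)>a)>a$ for some $a\in\,]0,1[$ and some $\eps_j\to0$. Each of these events meets $\Omega_{\eps_j,a}$. Choosing a point in each intersection, we contradict Lemma \ref{l:comp}. \qed

\section{Application}\label{s:appl}

In this section, we prove Theorem \ref{t:diss}. Fix $(f,G)\in\cW$.

\subsection{The dissipation identity}

Denote by the subscript $a$ a mollification in $x$ at the scale $a$, and let $\phi\in C_c^\infty(\RR^3_p)$. We have
\[ \partial_tf_a-\nabla_p\cdot(D\nabla_pf_a)=-v\cdot\nabla_xf_a-\nabla_p\cdot(K_Gf)_a . \]
Since $f$ is bounded and $G\in L^2$, the function $\phi f_a\in L^2$ solves a parabolic equation in $(t,p)$ with a source in $L^2_{t,x}H^{-1}_p$. The coefficients are smooth, and they are uniformly elliptic near the support of $\phi$. Extend them to a uniformly elliptic matrix on $\RR^3$. By duality, $L^2$ solutions of such an equation are unique. So $\phi f_a$ is the variational solution, and it belongs to $C_tL^2\cap L^2_{t,x}H^1_p$.

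\noindent We may now test against $\phi^2f_a$. The transport term drops out, and
\begin{equation}\label{e:loc}
\frac12\,\|\phi f_a(t)\|_{L^2}^2-\frac12\,\|\phi\,(f_0)_a\|_{L^2}^2+\int_0^t\!\!\iint D\nabla_pf_a\cdot\nabla_p(\phi^2f_a)=\int_0^t\!\!\iint(K_Gf)_a\cdot\nabla_p(\phi^2f_a).
\end{equation}
This bounds $\phi\nabla_pf_a$ in $L^2$, uniformly in $a$. Therefore $\phi\nabla_pf\in L^2$, and we can let $a\to0$ in \eqref{e:loc} for almost all $t$. As $\nabla_p\cdot K_G=0$, the right side becomes $\frac12\int_0^t\iint f^2\,K_G\cdot\nabla_p\phi^2$.

\noindent Take $\phi=\phi_0(p/N)$, with $\phi_0=1$ on the unit ball. The last integral is at most
\[ C\int_0^T\!\!\iint_{|p|\ge N}|G|\,\frac f\gamma . \]
It tends to zero as $N\to\infty$, by \eqref{e:bath} and $\cE\in L^1$. Since $D$ is bounded, the term of \eqref{e:loc} in which $D$ meets $\nabla_p\phi^2$ is $O(N^{-1}\|\phi D^{1/2}\nabla_pf\|_{L^2})$. Thus $D^{1/2}\nabla_pf\in L^2$, and the limit $N\to\infty$ gives \eqref{e:diss}.

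\subsection{The loss of strong compactness}

If the integral in \eqref{e:diss} were constant on a time interval, then $\nabla_pf=0$ there, because $D>0$. Being integrable, $f$ would vanish on this interval. This contradicts the conservation of mass. In particular,
\begin{equation}\label{e:strict}
\|f\|_{L^2([0,T]\times\RR^6)}^2<T\,\|f_0\|_{L^2}^2,\qquad\forall\,(f,G)\in\cW .
\end{equation}
Suppose that $f^{\eps_j}$ converges in probability in $L^2$. After extraction, it converges almost surely. With probability at least $1/2$, a point of $\Omega$ belongs to infinitely many of the events $\Omega_{\eps_j,1/2}$. Choose such a point at which the convergence holds. By Lemma \ref{l:comp}, the limit is the first component of an element of $\cW$. But its squared norm is $T\|f_0\|_{L^2}^2$, like that of each $f^{\eps_j}$. This contradicts \eqref{e:strict}. \qed

\end{document}
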